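\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\V}{\mathbb V}
\renewcommand{\H}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\Lin}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\phi}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{Lipschitz graphs with rotating tangent planes in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
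Rademacher's Theorem holds for intrinsic Lipschitz graphs in all real Heisenberg groups. We prove that it is false in the complex Heisenberg group. The counterexample has codimension two and is flat at small scales around every point, but at almost every point its tangent planes fill a circle. It is purely unrectifiable, although it carries a measure with positive and finite density at every point.
The obstruction is cohomological. In every Carnot group, at almost every point of a co-horizontal intrinsic Lipschitz graph, all flat blow-ups define the same class in Lie algebra cohomology. In codimension two this is the only constraint on uniqueness: flatness of the blow-ups implies differentiability almost everywhere if and only if each class contains finitely many planes.
As applications, we decide the validity of Rademacher's Theorem in codimension two for all Carnot groups of rank four, and in middle dimension for all groups of Heisenberg type.
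\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz graph in Euclidean space has a tangent plane at almost all of its points. Two deep companions of Rademacher's Theorem reach the same conclusion from much weaker information. By the Marstrand--Mattila criterion, a measure with positive lower and finite upper density whose tangents are flat is rectifiable; thus flat tangents cannot rotate as the scale changes. By Preiss's Theorem, the existence of a positive and finite density is already enough. See \cite{Mat,Pre}.

In Carnot groups the natural Lipschitz submanifolds are the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano. Vittone \cite{V} proved Rademacher's Theorem for them, in all codimensions, in the Heisenberg groups $\H^n$. One step of his proof is purely algebraic: the current carried by the graph determines the tangent plane up to at most two possibilities.

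We show that a finiteness property of this kind is necessary. In codimension two, in any Carnot group, whenever it fails one can make the tangent planes of a Lipschitz graph rotate forever on a set of positive measure. This happens in the complex Heisenberg group, where a single example contradicts the analogues of all three Euclidean theorems above.

\subsection{Carnot groups and intrinsic graphs}
Let $\G$ be a Carnot group, identified through the exponential map with its stratified Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$. We denote by $\delta_r$ the dilations, by $Q$ the homogeneous dimension, and by $\|\cdot\|$ the distance from $0$ in a fixed homogeneous distance. The \emph{rank} of $\G$ is $\dim\g_1$.

Throughout the paper $\V\subset\g_1$ is an Abelian subgroup of dimension $k\geq1$, with a basis $X_1,\dots,X_k$ that identifies it with $\R^k$. We fix a complement $U$ of $\V$ in $\g_1$ and set
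\[
\W:=U\oplus\g_2\oplus\dots\oplus\g_s .
\]
Then $\G=\W\V$, and every homogeneous subgroup complementary to $\V$ has this form for some $U$. We write $y=y(w)$ for the $U$-component of $w\in\W$. Measure-theoretic notions on $\W$ refer to the Lebesgue measure.

Given $\f:\W\to\V$, set $\Phi(w):=w\f(w)$ and $\gr_\f:=\Phi(\W)$. Let $\f_{w,r}:\W\to\V$ be the map whose graph is $\delta_{1/r}(\Phi(w)^{-1}\gr_\f)$. The map $\f$ is \emph{intrinsic Lipschitz} with constant $L$ if $|\f_{w,1}(w')|\leq L\|w'\|$ for all $w,w'\in\W$; this is the usual cone condition \cite{FS}. A \emph{blow-up} of $\f$ at $w$ is a locally uniform limit of $\f_{w,r_j}$ along a sequence $r_j\to0$.

We identify $S\in\Lin:=\operatorname{Hom}(U,\V)$ with the map $w\mapsto Sy(w)$ and call such maps \emph{linear}, or \emph{flat}. The graph of $S$ is the \emph{plane}
\[
U_S\oplus\g_2\oplus\dots\oplus\g_s,\qquad U_S:=\{u+Su:u\in U\}.
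\]
The map $\f$ is \emph{intrinsically differentiable} at $w$ if its blow-up there is unique and linear. We say that \emph{Rademacher's Theorem holds for $(\G,\V)$} if every intrinsic Lipschitz $\f:\W\to\V$ is intrinsically differentiable almost everywhere. Finally, we call $\f$ \emph{asymptotically flat} if
\[
\lim_{r\to0}\ \sup_{w\in\W}\ \inf_{S\in\Lin}\ \sup_{\|w'\|\leq1}|\f_{w,r}(w')-Sy(w')|=0 .
\]
All blow-ups of such a map, at every point, are linear.

Rademacher's Theorem was proved in codimension one in $\H^n$ \cite{FSSC} and in groups of type $\star$ \cite{FMS}, for graphs with normal target \cite{AM1}, and in all codimensions in $\H^n$ \cite{V}. Counterexamples were found by Julia, Nicolussi Golo and Vittone \cite{JNGV}, for instance in $\H^1\times\R$. They use a horizontal direction of $\V$ that commutes with $\W$, and none of their blow-ups is flat. This leaves open what happens in groups with a nondegenerate bracket, and whether flat blow-ups must be unique.

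\subsection{Failure of Rademacher's Theorem and consequences}
The \emph{complex Heisenberg group} $\H_\C$ is $\C^3$ with the bracket
\[
[(x,y,z),(x',y',z')]=(0,0,xy'-x'y).
\]
It is a six-dimensional group of Heisenberg type, with $Q=8$. Take for $\V$ the complex $x$-axis and for $U$ the complex $y$-axis. No nonzero element of $\V$ commutes with a complementary subgroup, so the construction of \cite{JNGV} is not available. The linear maps are $y\mapsto\alpha y+\beta\bar y$, with $\alpha,\beta\in\C$.

\begin{theorem}\label{thm:complex}
Let $\G=\H_\C$ and $L>0$. There exist an asymptotically flat, intrinsic Lipschitz map $\f:\W\to\V$ with constant $L$, and continuous functions $\alpha:\W\to\C$ and $b:\W\to(0,\infty)$, such that:
\begin{enumerate}
\item[(i)] at every $w\in\W$, each blow-up of $\f$ has the form
\[
y\longmapsto\alpha(w)\,y+b(w)\,e^{i\theta}\,\bar y\qquad\text{for some }\theta\in\R;
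\]
\item[(ii)] at almost every $w\in\W$, every value of $\theta$ occurs.
\end{enumerate}
In particular, the set where $\f$ is intrinsically differentiable is negligible.
\end{theorem}

Call a homogeneous distance on $\H_\C$ \emph{circular} if it is invariant under the automorphisms $(x,y,z)\mapsto(e^{i\theta}x,e^{i\theta}y,e^{2i\theta}z)$. The Carnot--Carath\'eodory and Kor\'anyi distances are circular. A \emph{$C^1_H$ hypersurface} is locally the zero set of a real function with continuous, nonzero Pansu differential.

\begin{corollary}\label{cor:measure}
Let $\f$ be as in Theorem~\ref{thm:complex}, and let $\mu$ be the image under $\Phi$ of the Lebesgue measure of $\W$. Then:
\begin{enumerate}
\item[(i)] $\mu$ is Ahlfors $6$-regular, and at every point of $\gr_\f$ each of its tangent measures is a Haar measure on a plane;
\item[(ii)] for every circular distance, $\lim_{r\to0}r^{-6}\mu(B(p,r))$ exists and is positive and finite at every $p\in\gr_\f$;
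\item[(iii)] $\mu$ vanishes on every $C^1_H$ hypersurface, hence on every $C^1_H$ submanifold of codimension two.
\end{enumerate}
\end{corollary}

Marstrand--Mattila criteria in Carnot groups were proved by Merlo in codimension one \cite{Mer2}, and by Antonelli and Merlo for tangents with a normal complement \cite{AM2}. Merlo also proved the density theorem in codimension one in $\H^n$ \cite{Mer1}. By Corollary~\ref{cor:measure}, neither statement extends to codimension two in $\H_\C$, even for measures on a graph with small Lipschitz constant.

\subsection{The cohomology class of a plane}
We return to an arbitrary Carnot group. Every $\omega\in\g_2^*$ defines a skew form $\omega(a,a'):=\omega([a,a'])$ on $\g_1$, and we regard $\g_2^*$ as a subspace of $\Lambda^2\g_1^*$. For $S\in\Lin$ define
\[
\xi_S^i(u+v):=(v-Su)_i\quad(u\in U,\ v\in\V),\qquad \xi_S:=\xi^1_S\wedge\dots\wedge\xi_S^k .
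\]
Thus $\xi_S$ is the conormal of the plane, normalized to equal $1$ on $X_1\wedge\dots\wedge X_k$. The \emph{class} $[S]$ is the image of $\xi_S$ in
\[
\Lambda^k\g_1^*/\mathcal I^k,\qquad \mathcal I^k:=\g_2^*\wedge\Lambda^{k-2}\g_1^*\qquad(\mathcal I^1:=0).
\]
This quotient is the part of weight $k$ of the Lie algebra cohomology $H^k(\g)$. In $\H^n$ it is Rumin's space of $k$-covectors, and the algebraic step of \cite{V} says that each class contains at most two planes.

\begin{theorem}\label{thm:class}
Let $\G$ and $k$ be arbitrary and let $\f:\W\to\V$ be intrinsic Lipschitz. At almost every $w\in\W$, all the linear blow-ups of $\f$ have the same class.
\end{theorem}

In codimension two this gives a complete criterion, valid in any step.

\begin{theorem}\label{thm:criterion}
Let $\G$ be a Carnot group and $k=2$. The following are equivalent:
\begin{enumerate}
\item[(a)] the map $S\mapsto[S]$ is finite-to-one;
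\item[(b)] every intrinsic Lipschitz $\f:\W\to\V$ is intrinsically differentiable at almost every point where all its blow-ups are linear;
\item[(c)] every asymptotically flat, intrinsic Lipschitz $\f:\W\to\V$ is intrinsically differentiable almost everywhere.
\end{enumerate}
In particular, {\rm(a)} is necessary for Rademacher's Theorem. The implications {\rm(a)$\Rightarrow$(b)$\Rightarrow$(c)} hold for every $k$.
\end{theorem}

\subsection{Rotating paths}
The counterexamples come from one construction, which works in any codimension. Fix $v_1,v_2\in\V$. For $\omega\in\g_2^*$ define $A_\omega\in\Lin$ by
\begin{equation}\label{eq:A}
A_\omega u:=\omega(v_1,u)\,v_2-\omega(v_2,u)\,v_1 .
\end{equation}

\begin{definition}
A smooth path $S:[0,1]\to\Lin$ is \emph{rotating} if there are $v_1,v_2\in\V$ and a smooth path $t\mapsto\omega_t\in\g_2^*$ such that, for every $t$,
\[
S'(t)=A_{\omega_t}\qquad\text{and}\qquad\omega_t\text{ vanishes on }U_{S(t)}\times U_{S(t)} .
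\]
\end{definition}

\begin{theorem}\label{thm:path}
Let $\G$ and $k$ be arbitrary and let $S$ be a rotating path. There exist an asymptotically flat, intrinsic Lipschitz map $\f:\W\to\V$ and a set of positive measure at each point of which the blow-ups of $\f$ are exactly the maps $S(t)$, $t\in[0,1]$.
\end{theorem}

Together with the known positive results, this settles the full Rademacher problem in several families.

\begin{corollary}\label{cor:families}
\begin{enumerate}
\item[(i)] Let $k=2$. If no homogeneous subgroup complementary to $\V$ is generated by its first layer, then Rademacher's Theorem fails for $(\G,\V)$. This is the case whenever $\dim\g_2>\binom{\dim\g_1-2}{2}$.
\item[(ii)] Let $k=2$ and let $\G$ have rank four and any step. Rademacher's Theorem holds for $(\G,\V)$ if and only if $\V$ is central or $\G=\H^2$.
\item[(iii)] Let $\G$ be of Heisenberg type and $k=\frac12\dim\g_1$. Rademacher's Theorem holds for $(\G,\V)$ if and only if $\G=\H^k$.
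\end{enumerate}
\end{corollary}

Statement (i) has no counterpart in codimension one, as $\H^1$ shows. Two questions are not answered here. We do not know whether condition (a) of Theorem~\ref{thm:criterion} forces blow-ups to be flat almost everywhere, so we do not claim that (a) suffices for Rademacher's Theorem. For $k\geq3$ we do not know whether (a) is necessary.

\subsection{Sketch of the proof}
It is enough to work in step two. Add to a smooth map a small loop in the plane of $v_1,v_2$, run at high frequency in a vertical direction $\omega$. If $\omega$ nearly vanishes on the tangent plane, the part of the intrinsic gradient that is linear in the perturbation is negligible. The quadratic part has nonzero mean, proportional to the area of the loop: it equals $\tau(A_\omega+E)$, where $\tau$ is a small parameter and $E$ oscillates with mean zero.

The key identity is that $E$ does not change the restriction of $\omega$ to the tangent plane. For this reason we can repeat the perturbation $N$ times along a rotating path. The gradient advances by $N\tau$, while the oscillations only add up to $\sqrt N\tau$ on average. A lamination then removes the error, at the price of abandoning a fraction of the domain of order $\sqrt N\tau$. The loss per unit of progress is of order $N^{-1/2}$, so we can travel along the path infinitely many times.

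Iterating spirals at separated scales goes back to Nash \cite{Nash}, and laminations are a standard tool in differential inclusions \cite{Mul}. Multiscale perturbations of intrinsic graphs appear in the work of Naor and Young \cite{NY}. The area swept by small loops is also what produces the irregular vertical curves of Kozhevnikov \cite{Koz} and of Antonelli and Young \cite{AY}. The proof of Theorem~\ref{thm:class} adapts the blow-up of the current in \cite{V}, and the passage to uniqueness uses the connectedness argument of that paper.

\subsection{Structure of the paper}
Section~\ref{sec:prel} collects preliminaries and describes the blow-ups of a limit of smooth graphs. Section~\ref{sec:constr} contains the construction. Theorem~\ref{thm:class} is proved in Section~\ref{sec:class}, and Theorems~\ref{thm:path}, \ref{thm:criterion} and~\ref{thm:complex} in Section~\ref{sec:proofs}. The two corollaries are proved in Section~\ref{sec:appl}.

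\section{Intrinsic Lipschitz graphs: blow-ups and limits of smooth graphs}\label{sec:prel}

\subsection{Blow-ups}
Since $\W$ is normal and $\V$ is Abelian,
\begin{equation}\label{eq:transl}
\begin{gathered}
\Phi(w)^{-1}\Phi(w')=\pi_w(w')\,\big(\f(w')-\f(w)\big),\\
\text{where}\quad\pi_w(w'):=\f(w)^{-1}w^{-1}w'\f(w)\in\W .
\end{gathered}
\end{equation}
Hence $\f_{w,1}(\pi_w(w'))=\f(w')-\f(w)$, and the Lipschitz condition reads
\[
|\f(w')-\f(w)|\leq L\|\pi_w(w')\| .
\]
Assume that it holds. The maps $\f_{w,r}$ vanish at $0$ and satisfy the same condition, so they are locally bounded and equicontinuous. They depend continuously on $r$. The set of blow-ups at $w$ is therefore a decreasing intersection of compact connected sets, and it is nonempty, compact and connected.

Let $\mu$ be the image of the Lebesgue measure under $\Phi$. As $\pi_w$ preserves Lebesgue measure, for every bounded Borel function $\chi$ with compact support we have
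\begin{equation}\label{eq:rescale}
r^{k-Q}\int\chi\big(\delta_{1/r}(\Phi(w)^{-1}x)\big)\,d\mu(x)=\int_\W\chi\big(w'\f_{w,r}(w')\big)\,dw' .
\end{equation}
It follows that $\mu$ is Ahlfors $(Q-k)$-regular on $\gr_\f$; see also \cite{FS}. In particular the Lebesgue Differentiation Theorem holds for $\mu$ \cite[Theorem~1.8]{Hei}.

\subsection{Groups of step two}
Until the end of Section~\ref{sec:constr}, $\G$ has step two. We identify $U$ with $\R^m$, with basis $e_1,\dots,e_m$, and write $w=(y,z)\in U\times\g_2$. On $\Lin$ we use the Hilbert--Schmidt norm. The group law $xx'=x+x'+\frac12[x,x']$ gives, for $w'=(y',z')$,
\begin{equation}\label{eq:coord}
\pi_w(w')=(\eta,\zeta),\qquad\eta=y'-y,\quad\zeta=z'-z-\tfrac12[y,\eta]-[\f(w),\eta].
\end{equation}

A map $\f:\W\to\V$ is \emph{admissible} if it is smooth and coincides with a linear map outside a compact set. For $u\in U$ let
\[
\nabla^\f_u:=\partial_u+\big(\tfrac12[y,u]+[\f,u]\big)\cdot\partial_z .
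\]
The \emph{intrinsic gradient} $S_\f:\W\to\Lin$ is defined by $S_\f u:=\nabla_u^\f\f$. It is constant outside a compact set. For $\psi\in C_c^\infty(\W,\V)$,
\begin{equation}\label{eq:pert}
S_{\f+\psi}u=S_\f u+\nabla^\f_u\psi+[\psi,u]\cdot\partial_z\f+[\psi,u]\cdot\partial_z\psi .
\end{equation}

For $\omega\in\g_2^*$ and $S,M\in\Lin$ we define two skew forms on $U$:
\[
\begin{aligned}
\omega_S(u,u')&:=\omega(u+Su,u'+Su'),\\
\omega[M](u,u')&:=\omega(Mu,u')+\omega(u,Mu').
\end{aligned}
\]
Since $\V$ is Abelian,
\begin{equation}\label{eq:affine}
\omega_{S+M}=\omega_S+\omega[M].
\end{equation}
These definitions, and \eqref{eq:affine}, make sense in any step.

\subsection{Moves and their limits}
A \emph{move of size $\ep$, supported in an open set $\Omega$}, replaces an admissible $\f$ by $\f+\psi$, where $\psi\in C_c^\infty(\Omega,\V)$ and
\[
\|S_{\f+\psi}-S_\f\|_\infty\leq\ep,\qquad|\psi(y,z')-\psi(y,z)|\leq\ep|z'-z|^{1/2}\quad\text{for all }y,z,z'.
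\]
Such a move does not change the intrinsic gradient outside $\Omega$.

We will build sequences of moves $\f_{j+1}=\f_j+\psi_j$, starting from a linear map $\f_0$. Write $S_j:=S_{\f_j}$ and
\[
M_j:=1+\|\partial_z\f_j\|_\infty+\|\nabla^{\f_j}S_j\|_\infty+\|\partial_zS_j\|_\infty,\qquad r_j:=\min\Big\{\frac{r_{j-1}}2,\frac{2^{-j}}{M_j}\Big\},
\]
with $r_{-1}:=1$. The number $r_j$ depends only on $\f_0,\dots,\f_j$. We always require that
\begin{equation}\label{eq:rule}
\|\psi_j\|_\infty\leq2^{-j}r_j .
\end{equation}
This costs nothing: every move constructed below can be chosen with arbitrarily small uniform norm, all its other properties being unchanged.

\begin{proposition}\label{prop:limit}
Let $(\f_j)$ be as above, and let the $j$-th move have size $s_j$. Assume that $s_j\to0$ and $\sup_j\|S_j\|_\infty<\infty$. Then $\f_j$ converges uniformly to an asymptotically flat, intrinsic Lipschitz map $\f$. For every $w\in\W$, the blow-ups of $\f$ at $w$ are exactly the cluster points of the sequence $(S_j(w))_j$.
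\end{proposition}

\begin{proof}
By \eqref{eq:rule}, the limit $\f$ exists and $\|\f-\f_{j+1}\|_\infty\leq2^{-j}r_{j+1}$. Let $r\in[r_{j+1},r_j]$, and let $w,w'$ be such that $|\eta|\leq r$ and $|\zeta|\leq r^2$ in \eqref{eq:coord}. We claim that
\begin{equation}\label{eq:flat}
|\f(w')-\f(w)-S_j(w)\eta|\leq C(s_j+2^{-j})\,r,
\end{equation}
with $C$ independent of $j,r,w,w'$.

Let $c(t)=(y+t\eta,z(t))$, $t\in[0,1]$, be the integral curve of $\nabla_\eta^{\f_{j+1}}$ starting at $w$. This vector field equals $\nabla_\eta^{\f_j}+[\psi_j,\eta]\cdot\partial_z$ and $|\psi_j|\leq1$, so $S_j$ varies by at most $CM_jr\leq C2^{-j}$ along $c$. The derivative of $\f_{j+1}\circ c$ is $S_{j+1}(c)\eta$. Therefore
\[
|\f_{j+1}(c(1))-\f_{j+1}(w)-S_j(w)\eta|\leq C(s_j+2^{-j})r .
\]
The points $w'$ and $c(1)$ have the same $U$-component, and
\[
z'-z(1)=\zeta+\int_0^1\big[\f(w)-\f_{j+1}(c(t)),\eta\big]\,dt
\]
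has norm at most $Cr^2$. Splitting $\f_{j+1}=\f_j+\psi_j$, we get
\[
|\f_{j+1}(w')-\f_{j+1}(c(1))|\leq CM_jr^2+Cs_jr\leq C(s_j+2^{-j})r .
\]
Since $\|\f-\f_{j+1}\|_\infty\leq2^{-j}r$, the claim follows.

For $r\geq r_0$ and $|\eta|\leq r$ we have $|\f(w')-\f(w)|\leq Cr$, because $\|\f-\f_0\|_\infty\leq2r_0$. Together with \eqref{eq:flat}, this shows that $\f$ is intrinsic Lipschitz. Moreover, \eqref{eq:flat} says that for $r\in[r_{j+1},r_j]$ the map $\f_{w,r}$ is within $C(s_j+2^{-j})$ of $S_j(w)$ on the box $\{|\eta|,|\zeta|\leq1\}$. Hence $\f$ is asymptotically flat. Every blow-up is then linear, so it is determined by its restriction to the box, and the last assertion follows.
\end{proof}

\section{Following a rotating path}\label{sec:constr}

Fix a rotating path $S(t)$, with its data $v_1,v_2,\omega_t$. In this section $C$ denotes constants that depend only on these data and on the splitting. They never depend on the maps $\f$ or on the sets $\Omega$, which are bounded open subsets of $\W$.

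\subsection{The effect of one loop}
Let $\gamma(s):=\sqrt2\,(\cos s\;v_1+\sin s\;v_2)$. For $\omega\in\g_2^*$ define $N_\omega(s)\in\Lin$ by
\[
N_\omega(s)u:=\omega(\gamma(s),u)\,\gamma'(s).
\]
The mean of $N_\omega$ over a period is $A_\omega$, and $N_\omega(s)-A_\omega$ is a linear combination of $\cos2s$ and $\sin2s$ with coefficients in $\Lin$. Moreover,
\[
\omega[N_\omega(s)](u,u')=\omega(\gamma,u)\,\omega(\gamma',u')-\omega(\gamma,u')\,\omega(\gamma',u)
\]
depends on $s$ only through $\gamma\wedge\gamma'=2v_1\wedge v_2$, which is constant. It therefore equals its mean:
\begin{equation}\label{eq:key}
\omega[N_\omega(s)-A_\omega]=0\qquad\text{for every }s .
\end{equation}

\begin{lemma}\label{lem:step}
For every $\ep\in(0,1)$ there is $c(\ep)>0$ with the following property. Let $\tau\in(0,1)$, let $\omega$ be one of the forms $\omega_t$, and let $\f$ be admissible with
\[
|\omega_{S_\f}|\leq c(\ep)\,\tau\qquad\text{on }\Omega .
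\]
Let $g\in L^\infty(\Omega,\Lin)$. Then there exist a move $\tilde\f=\f+\psi$ of size $C\sqrt\tau$ supported in $\Omega$, an open set $\Omega'\subset\Omega$ and a measurable map $E:\Omega\to\Lin$ such that:
\begin{enumerate}
\item[(i)] $\|S_{\tilde\f}-S_\f\|_\infty\leq C\tau$;
\item[(ii)] $|\Omega\setminus\Omega'|\leq\ep|\Omega|$, and $|S_{\tilde\f}-S_\f-\tau(A_\omega+E)|\leq\ep\tau$ on $\Omega'$;
\item[(iii)] $|E|\leq C$, $\ \omega[E]=0$, and $\big|\int_\Omega\langle g,E\rangle\big|\leq|\Omega|$.
\end{enumerate}
The norm $\|\psi\|_\infty$ can be taken arbitrarily small.
\end{lemma}

\begin{proof}
If $\omega=0$, take $\psi=0$ and $E=0$. Assume $\omega\neq0$.

\emph{Step 1: cutoffs and phase.} Choose $\kappa\in C_c^\infty(\Omega,[0,1])$ equal to $1$ on an open set $\Omega_1$ with $|\Omega_1|>(1-\ep/2)|\Omega|$. Choose $\chi\in C_c^\infty((0,1)^m,[0,1])$, depending only on $\ep$, equal to $1$ on an open set $D$ with $|D|>1-\ep/2$. Set $K:=1+\|\nabla\chi\|_\infty$.

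Let $r>0$ be small. In this proof the constants in $O(\cdot)$ may depend on everything except $r$. For $y\in U$ write $y=y_0+\eta$, with $y_0\in r\mathbb Z^m$ and $\eta\in[0,r)^m$, and define
\[
\vartheta(y,z):=\omega(z)-\tfrac12\omega(y_0,\eta)-\omega(\f,\eta)+\tfrac12\omega(S_\f\eta,\eta),
\]
where $\f$ and $S_\f$ are evaluated at $(y,z)$. On $\Omega$ we have
\begin{equation}\label{eq:phasez}
\partial_z\vartheta=\omega+O(r),\qquad\partial_z^2\vartheta=O(r).
\end{equation}
Inside each slab where $y_0$ is constant,
\begin{equation}\label{eq:phaseu}
\begin{aligned}
\nabla^\f_u\vartheta={}&\tfrac12\omega(y,u)+\omega(\f,u)-\tfrac12\omega(y_0,u)-\omega(S_\f u,\eta)-\omega(\f,u)\\
&+\tfrac12\omega(S_\f u,\eta)+\tfrac12\omega(S_\f\eta,u)+O(r^2)\\
={}&\tfrac12\,\omega_{S_\f}(\eta,u)+O(r^2).
\end{aligned}
\end{equation}

\emph{Step 2: the perturbation.} For a large constant $C_0$ set
\[
q:=\frac{\ep\tau}{C_0K},\qquad c(\ep):=\frac{\ep^2}{C_0^2K},\qquad a:=qr,\qquad\lambda:=\frac\tau{a^2},
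\]
and define
\[
\psi:=a\,\kappa\,\chi(\eta/r)\,\gamma(\lambda\vartheta).
\]
This map is smooth, because $\chi(\eta/r)$ vanishes near the boundaries of the slabs. It has compact support in $\Omega$, and $\|\psi\|_\infty=O(r)$.

We estimate the terms in \eqref{eq:pert} for $|u|=1$. Since $a\lambda r=\tau/q$, formula \eqref{eq:phaseu} gives
\[
|\nabla_u^\f\psi|\leq CqK+C\,\frac\tau q\,c(\ep)\tau+O(r)\leq\frac{2C}{C_0}\,\ep\tau+O(r).
\]
Next, $[\psi,u]\cdot\partial_z\f=O(r)$. Finally, by \eqref{eq:phasez} and $a^2\lambda=\tau$,
\[
[\psi,u]\cdot\partial_z\psi=\tau\kappa^2\chi^2N_\omega(\lambda\vartheta)u+O(r).
\]
For $C_0$ large and $r$ small we obtain
\begin{equation}\label{eq:onestep}
\big|S_{\tilde\f}-S_\f-\tau\kappa^2\chi^2N_\omega(\lambda\vartheta)\big|\leq\ep\tau\qquad\text{on }\Omega,
\end{equation}
which implies (i). For small $r$ we also have $|\psi|\leq Ca$ and $|\partial_z\psi|\leq Ca\lambda$. Taking the geometric mean of the two resulting bounds,
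\[
|\psi(y,z')-\psi(y,z)|\leq C\sqrt{a^2\lambda}\;|z'-z|^{1/2}=C\sqrt\tau\,|z'-z|^{1/2}.
\]
So the move has size $C\sqrt\tau$.

\emph{Step 3: the oscillating part.} Set
\[
E:=N_\omega(\lambda\vartheta)-A_\omega,\qquad\Omega':=\{w\in\Omega_1:\eta/r\in D\}.
\]
As $r\to0$ we have $|\Omega'|\to|D||\Omega_1|$, so (ii) follows from \eqref{eq:onestep}. The identity $\omega[E]=0$ is \eqref{eq:key}.

Integrate by parts in a direction of $\g_2$ on which $\omega\neq0$, using \eqref{eq:phasez} and $\lambda\to\infty$. This shows that $\int h\,e^{2i\lambda\vartheta}\to0$ for every $h\in C_c^\infty(\Omega)$, and then, by density, for every $h\in L^1(\Omega)$. Hence $\int_\Omega\langle g,E\rangle\to0$, and (iii) holds for small $r$.
\end{proof}

\subsection{Many loops}
\begin{lemma}\label{lem:many}
For every integer $N\geq1$ there is $\tau_N>0$ with the following property. Let $0<\tau\leq\tau_N$ and $0\leq t\leq1-N\tau$. Let $\f$ be admissible with $|S_\f-S(t)|\leq\tau^2$ on $\Omega$. Then there are $N$ successive moves of size $C\sqrt\tau$, supported in $\Omega$, such that all the resulting gradients are within $CN\tau$ of $S(t)$ on $\Omega$, and the last map $\tilde\f$ satisfies
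\[
\int_\Omega|S_{\tilde\f}-S(t+N\tau)|\leq C\sqrt N\,\tau\,|\Omega| .
\]
\end{lemma}

\begin{proof}
Set $t_i:=t+i\tau$ and $\omega^i:=\omega_{t_i}$. We define maps $\f^i$, open sets $\Omega_i$ and maps $E_i$, starting from $\f^0:=\f$ and $\Omega_0:=\Omega$. For $i=0,\dots,N-1$ we apply Lemma~\ref{lem:step} to $\f^i$ on $\Omega_i$, with the form $\omega^i$, a number $\ep_i$ chosen below, and
\[
g=G_i:=E_0+\dots+E_{i-1}.
\]
This produces $\f^{i+1}$, $\Omega_{i+1}\subset\Omega_i$ and $E_i$, which we extend by zero outside $\Omega_i$.

We must check the hypothesis of Lemma~\ref{lem:step}. Suppose that the first $i$ steps have been performed. Since $|S(t_{j+1})-S(t_j)-\tau A_{\omega^j}|\leq C\tau^2$, property (ii) gives
\begin{equation}\label{eq:track}
|S_{\f^i}-S(t_i)-\tau G_i|\leq C\Big(N\tau^2+\tau\sum_{j<i}\ep_j\Big)\qquad\text{on }\Omega_i .
\end{equation}
By (iii) we have $\omega^j[E_j]=0$, so
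\[
|\omega^i[G_i]|=\Big|\sum_{j<i}(\omega^i-\omega^j)[E_j]\Big|\leq CN^2\tau .
\]
The form $\omega^i$ vanishes on $U_{S(t_i)}$. Hence, by \eqref{eq:affine} and \eqref{eq:track},
\[
|\omega^i_{S_{\f^i}}|=\big|\omega^i[S_{\f^i}-S(t_i)]\big|\leq C_1\Big(N^2\tau+\sum_{j<i}\ep_j\Big)\tau\qquad\text{on }\Omega_i,
\]
for a constant $C_1$ that depends only on the path. Choose backwards
\[
\ep_{N-1}:=\frac1{2N},\qquad\ep_{i-1}:=\min\Big\{\frac{\ep_i}2,\frac{c(\ep_i)}{4C_1}\Big\},
\]
and then $\tau_N<1/N$ such that $2C_1N^2\tau_N\leq\min_ic(\ep_i)$. The right-hand side above is then at most $c(\ep_i)\tau$, as required. Note also that $\sum_i\ep_i\leq1/N$.

The uniform bound on the gradients follows from (i). By (iii),
\[
\|G_{i+1}\|^2_{L^2(\Omega)}\leq\|G_i\|^2_{L^2(\Omega)}+C|\Omega|,
\]
so that $\int_\Omega|G_N|\leq C\sqrt N|\Omega|$. We use \eqref{eq:track} on $\Omega_N$. On $\Omega\setminus\Omega_N$, which has measure at most $|\Omega|/N$, we use the bound $CN\tau$. This gives
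\[
\int_\Omega|S_{\f^N}-S(t_N)|\leq C\big(\sqrt N\tau+N\tau^2+\tau\big)|\Omega|\leq C\sqrt N\tau|\Omega| .\qedhere
\]
\end{proof}

\subsection{Returning to the path}
\begin{lemma}\label{lem:return}
Let $S_*\in\Lin$ and $R,\delta>0$. Let $\f$ be admissible with $|S_\f-S_*|\leq R$ on $\Omega$. There are a move $\tilde\f=\f+\psi$ of size $CR$, supported in $\Omega$, and an open set $\Omega'\subset\Omega$ such that
\[
|S_{\tilde\f}-S_*|\leq\delta\ \text{ on }\Omega',\qquad|\Omega\setminus\Omega'|\leq\frac CR\int_\Omega|S_\f-S_*|+\delta|\Omega| .
\]
The norm $\|\psi\|_\infty$ can be taken arbitrarily small.
\end{lemma}

\begin{proof}
Fix a smooth $H:\R\to[0,1]$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. For $p\in(0,1)$ let $h(\cdot,p)$ be the $1$-periodic function such that $h(s,p)=H(s/p)-s$ for $s\in[0,1]$. Then $h$ is smooth on $\R\times(0,1)$ and $|\partial_sh|\leq C/p$. Moreover, $\partial_sh=-1$ when the fractional part of $s$ exceeds $p$.

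Set $B:=S_\f-S_*$. For $\iota\in(0,R)$ let
\[
p:=\frac{(|B|^2+\iota^2)^{1/2}}{2R},
\]
a smooth function with values in $(0,1)$ on $\Omega$. Let $\kappa\in C_c^\infty(\Omega,[0,1])$ equal $1$ on an open set $\Omega_1$, and define
\[
\psi:=\frac\kappa\lambda\sum_{i=1}^mh(\lambda y_i,p)\,Be_i .
\]
As $\lambda\to\infty$, both $\psi$ and $\partial_z\psi$ are $O(1/\lambda)$. By \eqref{eq:pert},
\[
S_{\tilde\f}e_i=S_\f e_i+\kappa\,\partial_sh(\lambda y_i,p)\,Be_i+O(1/\lambda).
\]
Since $|B|/p\leq2R$, the move has size $CR$ for large $\lambda$.

Let $\Omega'$ be the open set of points of $\Omega_1$ at which the fractional parts of all the $\lambda y_i$ exceed $p$. There we have $S_{\tilde\f}=S_*+O(1/\lambda)$. By equidistribution and the continuity of $p$,
\[
\limsup_{\lambda\to\infty}|\Omega\setminus\Omega'|\leq|\Omega\setminus\Omega_1|+m\int_\Omega p\leq|\Omega\setminus\Omega_1|+\frac m{2R}\int_\Omega(|B|+\iota).
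\]
It suffices to choose $\iota$ and $|\Omega\setminus\Omega_1|$ small, and then $\lambda$ large.
\end{proof}

\subsection{One passage along the path}
\begin{proposition}\label{prop:pass}
For every $\ep\in(0,1)$ there is $\delta>0$ with the following property. Let $\f$ be admissible with $|S_\f-S(0)|\leq\delta$ on $\Omega$, and let $\delta'>0$. There are finitely many successive moves of size $\ep$, supported in $\Omega$, and an open set $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|\leq\ep|\Omega|$, such that:
\begin{enumerate}
\item[(i)] on $\Omega$, all the resulting gradients are within $\ep$ of the set $S([0,1])$;
\item[(ii)] for all $w\in\Omega'$ and $t\in[0,1]$, one of these gradients at $w$ is within $\ep$ of $S(t)$;
\item[(iii)] the last gradient is within $\delta'$ of $S(1)$ on $\Omega'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_2\geq1$ be large enough in terms of the constants of Lemmas~\ref{lem:many} and~\ref{lem:return} and of $\|S'\|_\infty$. Set $R:=\ep/(2C_2)$, and choose $N$ with $C_2^2/(R\sqrt N)\leq\ep/2$. Then choose an integer $n$ so large that $\tau:=1/(nN)$ satisfies
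\[
\tau\leq\tau_N,\qquad C_2\sqrt\tau\leq\ep,\qquad C_2N\tau\leq R .
\]
Let $\delta:=\tau^2$ and $\Omega^0:=\Omega$.

Suppose that the current gradient is within $\tau^2$ of $S(i/n)$ on an open set $\Omega^i\subset\Omega$, for some $i<n$. Apply Lemma~\ref{lem:many} on $\Omega^i$. The new gradient is within $R$ of $S_*:=S((i+1)/n)$ on $\Omega^i$. Apply Lemma~\ref{lem:return} on $\Omega^i$, with tolerance $\min\{\tau^2,\delta',\ep/(2n)\}$. We obtain an open set $\Omega^{i+1}\subset\Omega^i$ on which the gradient is within $\min\{\tau^2,\delta'\}$ of $S_*$, and
\[
|\Omega^i\setminus\Omega^{i+1}|\leq\Big(\frac{C_2^2\sqrt N\tau}R+\frac\ep{2n}\Big)|\Omega|\leq\frac\ep n\,|\Omega| .
\]
During these moves the gradient stays within $R+C_2R\leq\ep$ of $S_*$ on $\Omega^i$, and it does not change elsewhere. The set $\Omega':=\Omega^n$ has all the required properties.
\end{proof}

\section{Flat blow-ups and cohomology}\label{sec:class}

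In this section $\G$ has any step. We use the level-set description of co-horizontal graphs in \cite[Theorem~1.4]{V}: if $\f:\W\to\V$ is intrinsic Lipschitz, there are $\delta>0$ and a Lipschitz map $f:\G\to\R^k$ that vanishes on $\gr_\f$ and satisfies
\begin{equation}\label{eq:coercive}
\langle f(xv)-f(x),v\rangle\geq\delta|v|^2\qquad\text{for all }x\in\G,\ v\in\V .
\end{equation}
Let $\mathcal F$ be the set of maps that satisfy \eqref{eq:coercive} and have Lipschitz constant at most $\Lambda$, for fixed $\delta$ and $\Lambda$. It is convex and invariant under the rescalings $f\mapsto r^{-1}f(p\,\delta_r\,\cdot)$. For $f\in\mathcal F$ and $w\in\W$, the map $v\mapsto f(wv)$ is strongly monotone and Lipschitz, hence a bi-Lipschitz homeomorphism of $\R^k$. We normalize the Haar measure of $\G$ so that $dx=dw\,dv$ for $x=wv$.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
\emph{Step 1: closed forms.} Let $\mathcal N\subset\Lambda^k\g_1$ be the annihilator of $\mathcal I^k$. The class $[S]$ is determined by the numbers $\langle\xi_S,\nu\rangle$, $\nu\in\mathcal N$. For $\nu\in\mathcal N$ let $\sigma_\nu$ be the left-invariant form on $\G$ such that
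\[
\beta\wedge\sigma_\nu=\langle\beta,\nu\rangle\,dx\qquad\text{for every $k$-form }\beta .
\]
We claim that $d\sigma_\nu=0$. Let $\beta$ be a left-invariant $(k-1)$-form. The exterior derivative preserves weights, so the component of $d\beta$ in $\Lambda^k\g_1^*$ belongs to $\mathcal I^k$, and $d\beta\wedge\sigma_\nu=0$. Also $d(\beta\wedge\sigma_\nu)=0$, because $\G$ is unimodular. Thus $\beta\wedge d\sigma_\nu=0$ for every such $\beta$, which proves the claim.

\emph{Step 2: the measures associated with $f$.} Fix $\rho\in C_c^\infty(\R^k)$, nonnegative, with integral $1$ and support in the unit ball, and set $\rho_\ep:=\ep^{-k}\rho(\cdot/\ep)$. For $f\in\mathcal F$, $\nu\in\Lambda^k\g_1$ and $\chi\in C_c^\infty(\G)$ define
\[
T^\ep_{f,\nu}(\chi):=\int_\G\chi\,\rho_\ep(f)\,J_\nu f\,dx,\qquad J_\nu f:=\langle df_1\wedge\dots\wedge df_k,\nu\rangle .
\]
Only horizontal derivatives of $f$ occur here, so $|J_\nu f|\leq C$.

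For $\nu_0:=X_1\wedge\dots\wedge X_k$, the function $J_{\nu_0}f$ is the Jacobian of $v\mapsto f(wv)$, and $J_{\nu_0}f\geq\delta^k$ almost everywhere by \eqref{eq:coercive}. Change variables on each coset $w\V$. For every compact set $\mathcal K$ we get
\begin{equation}\label{eq:mass}
\int_{\mathcal K}\rho_\ep(f)\,dx\leq C_{\mathcal K}\qquad\text{uniformly in }\ep>0\text{ and }f\in\mathcal F .
\end{equation}
If $f$ vanishes on $\gr_\f$, the same change of variables shows that $T^\ep_{f,\nu_0}\rightharpoonup\mu$ as $\ep\to0$. We have $|T^\ep_{f,\nu}|\leq CT^\ep_{f,\nu_0}$ as measures. Hence there is a sequence $\ep_i\to0$ such that
\begin{equation}\label{eq:zeta}
T^{\ep_i}_{f,\nu}\rightharpoonup\zeta_\nu\,\mu\qquad\text{for every }\nu\in\mathcal N,
\end{equation}
where $\zeta_\nu\in L^\infty(\mu)$ depends linearly on $\nu$.

\emph{Step 3: a homotopy estimate.} Let $f,g\in\mathcal F$, $f^t:=(1-t)f+tg$ and $\nu\in\mathcal N$. We claim that
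\begin{equation}\label{eq:homotopy}
|T^\ep_{g,\nu}(\chi)-T^\ep_{f,\nu}(\chi)|\leq C_\chi\sup_{Z_\ep}|g-f|,
\end{equation}
where $Z_\ep$ is the set of $x\in\spt\chi$ such that $|f^t(x)|\leq\ep$ for some $t\in[0,1]$. The constant $C_\chi$ does not depend on $\ep$, $f$ or $g$.

For smooth $f$ and $g$, Cartan's formula gives
\[
\frac d{dt}\big(\rho_\ep(f^t)\,df^t_1\wedge\dots\wedge df^t_k\big)=d\beta_t,
\]
where
\[
\beta_t:=\rho_\ep(f^t)\sum_{i=1}^k(-1)^{i-1}(g_i-f_i)\,df_1^t\wedge\dots\wedge\widehat{df_i^t}\wedge\dots\wedge df_k^t .
\]
Since $\sigma_\nu$ is closed, Stokes' Theorem yields
\[
T^\ep_{g,\nu}(\chi)-T^\ep_{f,\nu}(\chi)=-\int_0^1\!\!\int_\G\langle d\chi\wedge\beta_t,\nu\rangle\,dx\,dt .
\]
Both sides involve only horizontal derivatives. Group mollifications of a Lipschitz map converge locally uniformly, and their horizontal derivatives converge boundedly in $L^1_{\rm loc}$. So the identity extends to $f,g\in\mathcal F$, and \eqref{eq:homotopy} follows from \eqref{eq:mass}.

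\emph{Step 4: blow-up.} Let $f\in\mathcal F$ vanish on $\gr_\f$. For almost every $w_0$, the point $p=\Phi(w_0)$ is a Lebesgue point of all the functions $\zeta_\nu$. Fix such a point, and assume that $\f_{w_0,r_j}\to S\in\Lin$. Set
\[
f^{(j)}(x):=r_j^{-1}f(p\,\delta_{r_j}x),\qquad\ell(wv):=v-Sy(w).
\]
After changing $\delta$ and $\Lambda$, all these maps belong to $\mathcal F$. Note that $J_\nu\ell=\langle\xi_S,\nu\rangle$.

Fix $\chi$, and let $\kappa_j\to0$ be the supremum of $|\f_{w_0,r_j}-S|$ over the projection of $\spt\chi$ to $\W$. Consider the homotopy $f^t$ from $f^{(j)}$ to $\ell$ and a point $x=wv\in Z_\ep$. The map $f^{(j)}$ vanishes on the graph of $\f_{w_0,r_j}$. So at the point $w\,(Sy(w))$ we have $\ell=0$ and $|f^{(j)}|\leq C\kappa_j$. By \eqref{eq:coercive} applied to $f^t$, it follows that $|v-Sy(w)|\leq C(\ep+\kappa_j)$. Hence $|f^{(j)}(x)-\ell(x)|\leq C(\ep+\kappa_j)$, and \eqref{eq:homotopy} gives
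\[
|T^\ep_{f^{(j)},\nu}(\chi)-T^\ep_{\ell,\nu}(\chi)|\leq C_\chi(\ep+\kappa_j).
\]
Take $\ep=\ep_i/r_j$ and let $i\to\infty$. By scaling and \eqref{eq:zeta},
\[
\Big|r_j^{k-Q}\!\int\chi\big(\delta_{1/r_j}(p^{-1}x)\big)\zeta_\nu\,d\mu-\langle\xi_S,\nu\rangle\!\int_\W\chi\big(w\,(Sy(w))\big)\,dw\Big|\leq C_\chi\kappa_j .
\]
Now let $j\to\infty$, using \eqref{eq:rescale} and the fact that $p$ is a Lebesgue point. As $\chi$ is arbitrary, $\langle\xi_S,\nu\rangle=\zeta_\nu(p)$ for every $\nu\in\mathcal N$. Thus $[S]$ depends only on $p$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
We first reduce to step two. Let $\pi$ be the projection onto $\G/(\g_3\oplus\dots\oplus\g_s)$. The notion of rotating path depends only on this quotient. If $\bar\f$ has the required properties in the quotient, then $\f:=\bar\f\circ\pi$ has them in $\G$, because $\f_{w,r}=\bar\f_{\pi(w),r}\circ\pi$.

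Assume then that the step is two. The reversed path $t\mapsto S(1-t)$ is rotating, with forms $-\omega_{1-t}$. For $n\geq1$ set $\ep_n:=2^{-n-1}$. Let $\delta_n$ be given by Proposition~\ref{prop:pass} with $\ep=\ep_n$, for the path $S$ if $n$ is odd and for the reversed path if $n$ is even.

Start from $\f_0:=S(0)$ and a ball $\Omega_1\subset\W$. At stage $n$, apply Proposition~\ref{prop:pass} on $\Omega_n$ with $\ep=\ep_n$ and $\delta'=\delta_{n+1}$, and call $\Omega_{n+1}$ the resulting subset. Property (iii) allows the next stage to begin. Every move is chosen so that \eqref{eq:rule} holds.

The sizes of the moves tend to zero, and all the gradients stay within distance $1$ of $S([0,1])$. So Proposition~\ref{prop:limit} applies. The set $\bigcap_n\Omega_n$ has measure at least $|\Omega_1|/2$. At each of its points, by properties (i) and (ii), the cluster set of $(S_j(w))_j$ is exactly $S([0,1])$.
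\end{proof}

The link between classes and rotating paths is the following computation.

\begin{lemma}\label{lem:fibre}
If $k=2$, every smooth path $S(t)$ with constant class is rotating.
\end{lemma}

\begin{proof}
The form $\omega_t:=-\frac d{dt}\xi_{S(t)}$ belongs to $\mathcal I^2=\g_2^*$. Let $M^1,M^2$ be the components of $S'(t)$, extended to linear forms on $\g_1$ that vanish on $\V$. Then
\begin{equation}\label{eq:derivative}
\omega_t=M^1\wedge\xi^2_{S(t)}+\xi^1_{S(t)}\wedge M^2 .
\end{equation}
This form vanishes on $U_{S(t)}$. For $u\in U$ we have $\omega_t(X_1,u)=M^2u$ and $\omega_t(X_2,u)=-M^1u$. With $v_1=X_1$ and $v_2=X_2$, definition \eqref{eq:A} gives $A_{\omega_t}=S'(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assume (a), with $k$ arbitrary. By Theorem~\ref{thm:class}, at almost every point where all blow-ups are linear they form a finite set. This set is connected, so it has one element. This proves (b), and (b) clearly implies (c).

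Now let $k=2$ and suppose that (a) fails. Some level set of the polynomial map $S\mapsto[S]$ is then an infinite real algebraic set. Such a set is a finite union of smooth submanifolds \cite[Section~2.9]{BCR}, so it contains a nonconstant smooth path. By Lemma~\ref{lem:fibre} and Theorem~\ref{thm:path}, statement (c) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
\emph{Step 1: the classes.} In $\H_\C$ the space $\g_2^*$ is spanned by the real and imaginary parts of $dx\wedge dy$. Write $S=(\alpha,\beta)$ for the map $y\mapsto\alpha y+\beta\bar y$; note that $|S|^2=2|\alpha|^2+2|\beta|^2$. We have $\xi_S^1+i\xi^2_S=dx-\alpha\,dy-\beta\,d\bar y$, and therefore
\[
\xi_S=\frac i2\Big((dx-\alpha\,dy)\wedge(d\bar x-\bar\alpha\,d\bar y)-|\beta|^2dy\wedge d\bar y\Big)+\operatorname{Im}\big(\bar\beta\,dx\wedge dy\big).
\]
So $[S]$ depends only on $\alpha$ and $|\beta|$. By Lemma~\ref{lem:fibre}, every circle $t\mapsto(\alpha,e^{2\pi it}\beta)$ is a rotating path.

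\emph{Step 2: the iteration.} Start from $\f_0(y,z):=2\bar y$. Let $\ep_n:=2^{-n-2}$, and let $B_n$ be the Euclidean ball of radius $n$ in $\W\equiv\R^4$. Suppose that $\f^*$ is the admissible map available at the beginning of stage $n\geq1$.

For $w\in\overline{B_n}$, apply Proposition~\ref{prop:pass} with $\ep=\ep_n$ to the circle starting at $S_{\f^*}(w)$, and let $\delta(w)$ be the resulting number. Choose an open ball around $w$ on which
\[
|S_{\f^*}-S_{\f^*}(w)|\leq\min\{\delta(w),\ep_n\}.
\]
Finitely many of these balls cover $\overline{B_n}$. Intersect each with $B_n$ and remove the closures of the preceding ones. We obtain disjoint open sets that cover $B_n$ up to a null set. On these sets, one after the other, perform the moves of Proposition~\ref{prop:pass} for the corresponding circles, always respecting \eqref{eq:rule}. The moves on one set do not affect the gradient on the others.

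During stage $n$ the following two properties hold.
\begin{itemize}
\item At every point, each of $\alpha$ and $|\beta|$ stays within $2\ep_n$ of its value at the beginning of the stage.
\item At every $w\in B_n$ outside a set of measure $\ep_n|B_n|$, the gradient passes within $2\ep_n$ of each point of the circle through $S_{\f^*}(w)$.
\end{itemize}

\emph{Step 3: the limit.} Write $S_j=(\alpha_j,\beta_j)$ for the resulting sequence of gradients. Since $\sum_n2\ep_n=1/2$, the continuous functions $\alpha_j$ and $|\beta_j|$ converge uniformly to continuous functions $\alpha$ and $b$, with $|\alpha|\leq1/2$ and $3/2\leq b\leq5/2$. Proposition~\ref{prop:limit} gives an asymptotically flat, intrinsic Lipschitz map $\f$ that satisfies (i). Since $\sum_n\ep_n|B_n|<\infty$, almost every $w$ is exceptional at only finitely many stages. This gives (ii).

Finally, for $0<\lambda<1$ the map $(x,y,z)\mapsto(x,y/\lambda,z/\lambda)$ is an automorphism that commutes with dilations. It sends $\gr_\f$ to the graph of $\f(\lambda y,\lambda z)$. This map has the same properties, with $\lambda\alpha$ and $\lambda b$ in place of $\alpha$ and $b$, and its Lipschitz constant is $O(\sqrt\lambda)$.
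\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
For $S\in\Lin$ let $\mu_S$ be the image of Lebesgue measure under $w\mapsto w\,(Sy(w))$. It is a Haar measure on the plane of $S$. By \eqref{eq:rescale}, if $\f_{w,r_j}\to S$, then the rescalings of $\mu$ at $p=\Phi(w)$ converge to $\mu_S$. Ahlfors regularity was noted in Section~\ref{sec:prel}, so (i) follows.

By homogeneity $\mu_S$ gives no mass to spheres centred at $0$. Hence, along the same sequence,
\[
r_j^{-6}\mu(B(p,r_j))\to\mu_S(B(0,1)).
\]
The automorphism $(x,y,z)\mapsto(e^{i\theta}x,e^{i\theta}y,e^{2i\theta}z)$ preserves $\V$, $\W$ and the Lebesgue measure of $\W$. It therefore sends $\mu_{(\alpha,\beta)}$ to $\mu_{(\alpha,e^{2i\theta}\beta)}$. For a circular distance, the number $\mu_S(B(0,1))$ is thus the same for all blow-ups $S$ at $w$. This proves (ii).

Suppose that a $C^1_H$ hypersurface $\Sigma$ has positive $\mu$-measure. Choose a density point $p=\Phi(w)\in\Sigma$ such that $w$ satisfies Theorem~\ref{thm:complex}(ii), and let $F$ define $\Sigma$ near $p$. Let $q$ belong to the plane of a blow-up obtained along $r_j\to0$. By Ahlfors regularity and the density property, there are $p_j\in\Sigma\cap\gr_\f$ with $\delta_{1/r_j}(p^{-1}p_j)\to q$. So the Pansu differential of $F$ at $p$ vanishes at $q$. But the planes of $(\alpha(w),b(w))$ and $(\alpha(w),-b(w))$ together span $\g$. The differential is then zero, a contradiction.
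\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
(i) We first observe that $[U_S,U_S]=\g_2$ implies that $U_S$ generates the whole plane of $S$. Let $\mathfrak h_j$ be the layers of the algebra generated by $U_S$, and assume that $\mathfrak h_i=\g_i$ for $2\leq i\leq j$. For $v\in\V$, $u\in U_S$ and $h\in\mathfrak h_{j-1}$,
\[
[v,[u,h]]=[[v,u],h]+[u,[v,h]]\in\mathfrak h_{j+1}.
\]
Hence $\mathfrak h_{j+1}=\g_{j+1}$, and the observation follows by induction.

Under the assumption of (i), for every $S$ there is therefore a nonzero $\omega\in\g_2^*$ that vanishes on $U_S$. It also vanishes on $\V$, so it has the form
\[
\omega=M^1\wedge\xi_S^2+\xi^1_S\wedge M^2
\]
for some nonzero $M\in\Lin$. As in \eqref{eq:derivative}, the derivative of $S\mapsto[S]$ in the direction $M$ is zero. So the differential of this map is nowhere injective. By the Constant Rank Theorem, applied where the rank is maximal, some level set is infinite, and Theorem~\ref{thm:criterion} applies. The last sentence of (i) follows from $\dim[U_S,U_S]\leq\binom{\dim U}2$.

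(ii) If $\V$ is central, then $\W$ is a Carnot group, intrinsic Lipschitz maps are Lipschitz maps $\W\to\R^2$, and Pansu's Theorem \cite{Pan} applies. If $\G=\H^2$, we use \cite[Theorem~1.1]{V}.

Conversely, assume that Rademacher's Theorem holds and that $\V$ is not central. By (i) we have $\dim\g_2=1$. Let $\omega$ span $\g_2^*$; then $\omega(v,\cdot)\neq0$ for some $v\in\V$.

Suppose that $\omega$ has rank two. Since it vanishes on $\V$, we can write $\omega=\xi\wedge\eta$ with $\eta|_\V=0$ and $\xi|_\V\neq0$. Choose $\xi'$ with $(\xi\wedge\xi')(X_1,X_2)=1$. The forms $\xi\wedge(\xi'+t\eta)$, $t\in\R$, are the conormals of infinitely many planes with the same class. This contradicts Theorem~\ref{thm:criterion}.

So $\omega$ has rank four. Given $a\in\g_1$, there are $a',a''\in\g_1$ that commute with $a$ and whose bracket spans $\g_2$. The Jacobi identity gives $[a,\g_2]=0$. Hence $\G$ has step two, and $\G=\H^2$.

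(iii) If $\dim\g_2=1$, then $\G=\H^k$ and we use \cite[Theorem~1.1]{V}. Assume that $\dim\g_2\geq2$. By the definition of Heisenberg type \cite{Kap}, there are a scalar product on $\g_1$ and forms $\omega^i=\langle J_i\,\cdot,\cdot\rangle\in\g_2^*$, $i=1,2$, where $J_1,J_2$ are anticommuting orthogonal complex structures.

Since $\V$ is Abelian and has half the dimension of $\g_1$, we have $J_1\V=J_2\V=\V^\perp$. Hence both forms vanish on $\V^\perp$, and $J_1J_2$ preserves $\V$. Let $S_\perp\in\Lin$ satisfy $U_{S_\perp}=\V^\perp$. Fix a unit vector $v_1\in\V$ and set $v_2:=J_1J_2v_1$, a unit vector orthogonal to $v_1$. Define
\[
\begin{gathered}
\omega_t:=\cos t\;\omega^1+\sin t\;\omega^2,\qquad\hat\omega_t:=\sin t\;\omega^1-\cos t\;\omega^2,\\
S(t):=S_\perp+A_{\hat\omega_t}.
\end{gathered}
\]
Then $S'(t)=A_{\omega_t}\neq0$. By \eqref{eq:affine}, the form $(\omega_t)_{S(t)}$ equals $\omega_t[A_{\hat\omega_t}]$, which is the restriction to $U$ of
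\[
\hat\omega_t(v_1,\cdot)\wedge\omega_t(v_2,\cdot)-\hat\omega_t(v_2,\cdot)\wedge\omega_t(v_1,\cdot).
\]
Let $J$ and $\hat J$ be the complex structures associated with $\omega_t$ and $\hat\omega_t$. They anticommute, and $J\hat J=-J_1J_2$. Therefore $Jv_2=\hat Jv_1$ and $\hat Jv_2=-Jv_1$, so both wedge products vanish. Thus $S$ is a nonconstant rotating path, and Theorem~\ref{thm:path} concludes the proof.
\end{proof}

\end{document}
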